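\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\newcommand\NN{\mathbb N}
\newcommand\ZZ{\mathbb Z}
\newcommand\RR{\mathbb R}
\newcommand\kk{\Bbbk}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cE{\mathcal E}
\newcommand\cK{\mathcal K}
\newcommand\fm{\mathfrak m}
\newcommand\fn{\mathfrak n}
\newcommand\fq{\mathfrak q}
\newcommand\fM{\mathfrak M}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\dv{div}
\DeclareMathOperator\Div{Div}
\DeclareMathOperator\ord{ord}
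\DeclareMathOperator\rank{rank}
\DeclareMathOperator\Frac{Frac}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\Spec{Spec}

\begin{document}

\title{Retracts of toric singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every retract of a log regular local ring is log regular,
in equal and in mixed characteristic. The toric structure of the
retract comes from a subset of the monomial generators of the ambient
ring, and this classifies the retracts of complete normal monoid
algebras. Over an algebraically closed field we also show, without
normality, that retracts of complete monoid algebras are complete
monoid algebras.
\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}

A subring $B$ of a commutative ring $A$ is a \emph{retract} of $A$ if
there is a ring homomorphism $e\colon A\to B$ that is the identity on
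$B$. Costa~\cite{Cos77} asked whether every algebra retract of a
polynomial ring over a field is a polynomial ring. His question
contains the Zariski cancellation problem, so Gupta's
counterexample~\cite{Gup14} answers it negatively in positive
characteristic. The local version, on the other hand, always holds.

\begin{theorem}[\cite{Cos77}]\label{thm:Costa}
A retract of a regular Noetherian ring is regular.
\end{theorem}

Bruns and Gubeladze~\cite{BG02} took up the retract problem for toric
rings. They conjectured that, over an algebraically closed field, a
graded retract of the algebra of a lattice polytope is again such an
algebra, and they proved this for retracts of Krull dimension at most
two. Epstein and Nguyen~\cite{EN14} proved the analogous statement for
graded retracts of Stanley--Reisner rings. The difficulty is that a
retraction need not respect monomials, so there is no evident torus
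acting on its image.

In this article we solve the retract problem for toric singularities,
with no grading and, in the normal case, with no ground field. That is,
we extend Theorem~\ref{thm:Costa} from regular local rings to the log
regular local rings of Kato~\cite{Kat94}. The retraction is not assumed
to be compatible with any logarithmic structure. We use the following
conventions.

\begin{notation}\label{not:intro}
\begin{enumerate}
\item An \emph{affine monoid} $M$ is a finitely generated submonoid of
a lattice. It is \emph{positive} if $0$ is its only unit, and
\emph{normal} if $M=\ZZ M\cap\RR_{\ge0}M$. For positive $M$ we put
$M^+=M\smallsetminus\{0\}$. The irreducible elements of $M$ form its
\emph{Hilbert basis}, and $\kk[[M]]$ is the completion of
$\kk[M]=\bigoplus_{m\in M}\kk x^m$ at its monomial maximal ideal. A
\emph{face} of $M$ is a submonoid $F$ such that $m+m'\in F$, with
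$m,m'\in M$, implies $m,m'\in F$.
\item A submonoid $N$ of a positive affine monoid $F$ is a \emph{local
retract} of $F$ if there is a homomorphism $\rho\colon F\to N$ that is
the identity on $N$ and satisfies $\rho^{-1}(0)=\{0\}$. An irreducible
element of $N$ is then irreducible in $F$. Hence a local retract of a
face of $M$ is generated by a subset of the Hilbert basis of $M$.
\item Let $(A,\fm,\kk)$ be a Noetherian local ring. A \emph{toric
chart} of $A$ is a homomorphism $\alpha\colon M\to(A,\cdot)$ from a
positive normal affine monoid such that
\[
\fm=\alpha(M^+)A\qquad\text{and}\qquad\dim A=\rank M.
\]
We call $A$ \emph{log regular} if it has a toric chart. Regular local
rings are those with a toric chart $\NN^d\to A$.
\end{enumerate}
\end{notation}

Our main result finds a toric chart of the retract inside any given
chart of the ambient ring.

\begin{theorem*}[Theorem~\ref{thm:main}]
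Let $\alpha\colon M\to A$ be a toric chart and let $e\colon A\to B$ be
a retraction. There is a local retract $N$ of a face of $M$ such that
$e\circ\alpha|_N$ is a toric chart of $B$. In particular, every retract
of a log regular local ring is log regular.
\end{theorem*}

It follows that, for normal $M$ and any field $\kk$, the algebra
retracts of $\kk[[M]]$ are, up to isomorphism, exactly the finitely many
rings $\kk[[N]]$ with $N$ as in the theorem. It also follows that every
retract of a normal toric variety has toric singularities
(Corollaries~\ref{cor:classification} and~\ref{cor:varieties}).

The proof lifts the retraction to total coordinate rings. Cox's
construction~\cite{Cox95} presents a toric ring as the degree zero part
of a regular ring with one variable for each facet. Maps do not in
general lift to these rings, and Brown and Buczy\'nski~\cite{BB13}
describe maps of toric varieties by multivalued expressions for this
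reason. We instead add one variable for each prime divisor of $B$ on
which the image of a monomial vanishes, after which $e$ does lift. The
inclusion $B\subseteq A$ lifts by the classical pullback of
divisors~\cite{Sam64}, once the divisors that it contracts are removed.
The existence of $e$ forces their equations to map to units, so they can
be inverted. Theorem~\ref{thm:Costa} then applies to the lifted
retraction.

The same lifting produces a torus action on the retract when $M$ is
not normal.

\begin{theorem*}[Theorem~\ref{thm:nonnormal}]
Let $\kk$ be an algebraically closed field and let $M$ be any positive
affine monoid. Every $\kk$-algebra retract of $\kk[[M]]$ is isomorphic to
$\kk[[N]]$ for a positive affine monoid $N$.
\end{theorem*}

The graded statement conjectured in~\cite{BG02} is a special case
(Corollary~\ref{cor:polytopal}). We do not treat nonnormal monoids in
mixed characteristic.

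\section{Toric Singularities of Kato}\label{s:background}

In~\cite[Definition~2.1]{Kat94}, a homomorphism $\alpha\colon M\to A$
from a positive normal affine monoid, with $\alpha(M^+)\subseteq\fm$,
is log regular if $A/\alpha(M^+)A$ is regular of dimension
$d=\dim A-\rank M$. Lifting a regular system of parameters of this
quotient gives a toric chart $M\oplus\NN^d\to A$. Thus
Notation~\ref{not:intro} describes the same class of rings. It contains
all local rings of normal toric varieties over a field. It also contains
the rings $\ZZ_p[[M]]/(p-f)$, where $f$ has no constant term.

\subsection{Properties of toric charts}
We need the following results.

\begin{theorem}[{\cite[Theorem~4.1, Propositions~7.1 and~7.2,
Theorem~8.2]{Kat94}}]\label{thm:Kato}
Let $\alpha\colon M\to A$ be a toric chart.
\begin{enumerate}
\item The ring $A$ is a normal domain.
\item For each face $F$ of $M$, the map
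$F\to A/\alpha(M\smallsetminus F)A$ is a toric chart.
\item Let $Q=\NN^s\oplus\ZZ^d$, and let $M\to Q$ be an injective
homomorphism with $\ZZ Q/\ZZ M$ torsion free. Then
$A\otimes_{\ZZ[M]}\ZZ[Q]$ is a regular ring.
\end{enumerate}
\end{theorem}

Part (3) is an instance of the fact that a log smooth scheme over a log
regular scheme is log regular. Here the characteristic monoids are free,
so log regularity implies regularity.

\subsection{Elementary properties of retracts}
Let $e\colon A\to B$ be a retraction. If $(A,\fm,\kk)$ is Noetherian and
local, then so is its quotient $B$, with maximal ideal
$\fn=e(\fm)=\fm\cap B$ and residue field $\kk$. If $A$ is a domain, then
\begin{equation}\label{eqn:intersection}
A\cap\Frac B=B,
\end{equation}
because $b'a=b$ with $b,b'\in B$ implies $b'e(a)=b$. In particular, a
retract of a normal domain is normal.

For completeness we recall a proof of Theorem~\ref{thm:Costa}.
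Localizing at a prime of $B$ and at its preimage under $e$, we may
assume that $A$ is local. The map $\fn/\fn^2\to\fm/\fm^2$ is split
injective. Hence the composite
\[
\Sym(\fn/\fn^2)\longrightarrow\gr_\fn B\longrightarrow
\gr_\fm A=\Sym(\fm/\fm^2)
\]
is injective, and the first arrow is an isomorphism.

\section{Retracts of Log Regular Rings}\label{s:normal}

Fix a toric chart $\alpha\colon M\to A$ and a retraction
$e\colon A\to B$. Then $(B,\fn,\kk)$ is a Noetherian normal local
domain. Put $K=\Frac B$ and $L=\ZZ M$. Until Theorem~\ref{thm:main} we
assume that
\begin{equation}\label{eqn:nonzero}
e(\alpha(m))\neq0\qquad\text{for all }m\in M.
\end{equation}
Thus $e\circ\alpha$ extends to a homomorphism $\gamma\colon L\to K^\times$.
Let $D_1,\dots,D_r$ be the prime divisors of $\Spec B$ that occur in the
divisors of the elements $\gamma(m)$, and define linear forms
$w_1,\dots,w_r$ on $L$ by
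\[
\dv\gamma(m)=\sum_{i=1}^r w_i(m)D_i.
\]
Let $w_{r+1},\dots,w_s$ be the primitive inner normals of the facets of
$\RR_{\ge0}M$, and set $w=(w_1,\dots,w_s)\colon L\to\ZZ^s$. For
$p\in\ZZ^s$ we write $p'\in\ZZ^r$ for its first $r$ coordinates. The map
$w$ is injective, and
\begin{equation}\label{eqn:w}
w^{-1}(\NN^s)=M,\qquad w(m)'\neq0\quad\text{for }m\in M^+.
\end{equation}
The last assertion holds because $\gamma(m)\in\fn$ is not a unit.

\subsection{Two graded rings}\label{ss:rings}
Embed $M$ in $\NN^s\oplus L$ by $m\mapsto(w(m),m)$, and let
\[
\cA=A\otimes_{\ZZ[M]}\ZZ[\NN^s\oplus L].
\]
This ring is spanned over $A$ by \emph{monomials} $X^pU^m$, with
$p\in\NN^s$ and $m\in L$, subject to $\alpha(m)=X^{w(m)}U^m$ for
$m\in M$. We call $p$ the \emph{exponent} of $X^pU^m$. We grade $\cA$ by
$\ZZ^s$, with $A$ in degree zero and $\deg X^pU^m=p-w(m)$.

\begin{lemma}\label{lem:A}
The ring $\cA$ is a regular domain with $\cA_0=A$. The degree of a
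homogeneous unit lies in $w(L)$. Every nonzero homogeneous element is a
homogeneous unit times a product of homogeneous prime elements.
\end{lemma}

\begin{proof}
Regularity is Theorem~\ref{thm:Kato}(3), and $\cA_0=A$ follows
from~\eqref{eqn:w}. Distinct minimal primes of $\cA$ would be
homogeneous and comaximal. This is impossible because $\cA_0$ is local,
so $\cA$ is a domain. A unit has nonzero image in
$\cA/(X_1,\dots,X_s)=\kk[L]$, whose degrees lie in $w(L)$.

A minimal prime $\mathfrak p$ of a nonzero homogeneous element is
homogeneous of height one, and hence invertible. Write $1=\sum a_ib_i$
with $a_i\in\mathfrak p$ and $b_i\in\mathfrak p^{-1}$ homogeneous of
opposite degrees. Some $a_ib_i\in A$ is a unit, and then
$\mathfrak p=a_i\cA$. This gives the factorization.
\end{proof}

On the side of $B$ we use the ring of sections of the divisors $D_i$, as
in~\cite{EKW04}. For $g\in K^\times$ and $n\in\ZZ^r$, put
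$\Div(gt^n)=\dv g+\sum n_iD_i$. Let
\[
\cB=\bigoplus_{n\in\ZZ^r}\cB_n\subseteq K[t_1^{\pm1},\dots,t_r^{\pm1}],
\qquad
\cB_n=\{gt^n\mid\Div(gt^n)\ge0\}\cup\{0\}.
\]
Then $\cB_0=B$ and $\Div t_i=D_i$. A homogeneous element $y\ne0$ is a
unit exactly when $\Div y=0$. The degrees of the homogeneous units form
the lattice
\[
\Lambda=\Big\{n\in\ZZ^r\ \Big|\ \sum n_iD_i\text{ is principal}\Big\}.
\]
The homogeneous nonunits span an ideal $\fM$, with $\fM_n=\fn\cB_n$ for
$n\in\Lambda$ and $\fM_n=\cB_n$ otherwise. The quotient
$\cK=\cB/\fM\cong\kk[\Lambda]$ is a domain in which every nonzero
homogeneous element is invertible. Hence $\fM/\fM^2$ has a homogeneous
basis over $\cK$.

The retraction $e$ extends to a ring homomorphism
$\eps\colon\cA\to\cB$, given by
\begin{equation}\label{eqn:eps}
\eps(X^p)=t^{p'},\qquad\eps(U^m)=\gamma(m)t^{-w(m)'}.
\end{equation}
Indeed, these formulas respect the defining relations, and
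$\Div\eps(U^m)=0$. The map $\eps$ sends $\cA_d$ to $\cB_{d'}$. The image
of a monomial with exponent $p$ is a unit if $p'=0$, and lies in $\fM$
otherwise.

\subsection{Lifting the inclusion}\label{ss:lifting}
Choose a homogeneous generator $\pi$ for each homogeneous height one
prime of $\cA$, and let $v_\pi$ be its valuation. There are three cases.
\begin{itemize}
\item If $\pi\cA\cap B=0$, then $v_\pi$ vanishes on $K^\times$.
\item If $\pi\cA\cap B$ is the ideal of a prime divisor $D$, then
$v_\pi|_K=c_\pi\ord_D$ for a positive integer $c_\pi$. We say that $\pi$
\emph{lies over} $D$.
\item If $\pi\cA\cap B$ has height at least two, we call $\pi$
\emph{exceptional}. Let $\cE$ be the set of these $\pi$.
\end{itemize}
Only finitely many $\pi$ lie over a given $D$, since they all divide
every element of its ideal. Let $h_D$ be the product of the
corresponding $\pi^{c_\pi}$, and define $h_E$ multiplicatively for any
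Weil divisor $E$. By Lemma~\ref{lem:A}, each $g\in K^\times$ has a
factorization
\begin{equation}\label{eqn:factor}
g=u\cdot h_{\dv g}\cdot\prod_{\pi\in\cE}\pi^{v_\pi(g)},
\end{equation}
where $u$ is a homogeneous unit of $\cA$ and almost all exponents
vanish.

\begin{lemma}\label{lem:divisors}
For $\pi\in\cE$, the element $\eps(\pi)$ is a unit of $\cB$. For every
effective divisor $E$ on $\Spec B$, we have $\Div\eps(h_E)=E$.
\end{lemma}

\begin{proof}
Suppose that $\fq=\pi\cA\cap B$ is nonzero. For $0\ne b\in\fq$ we have
$b=\eps(b)=\eps(\pi)\eps(b/\pi)$. Therefore $\eps(\pi)\ne0$ and
\[
0\le\Div\eps(\pi)\le\dv b.
\]
So $\fq$ is contained in the ideal of every component of
$\Div\eps(\pi)$. If $\pi$ is exceptional, there are no such components.
If $\pi$ lies over $D$, then $\Div\eps(\pi)$ is a multiple of $D$.

It follows that $\Div\eps(h_D)$ is a multiple of $D$ for every prime
divisor $D$. Choose $g\in B$ with $\ord_Dg=1$, apply $\eps$
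to~\eqref{eqn:factor}, and compare the co\-effi\-cients of $D$. This
gives $\Div\eps(h_D)=D$.
\end{proof}

\begin{proposition}\label{prop:regular}
The ring $\cB$ is Noetherian and regular.
\end{proposition}

\begin{proof}
The ring
\[
\cA'=\cA[\pi^{-1}\mid\pi\in\cE][z_1^{\pm1},\dots,z_r^{\pm1}]
\]
is Noetherian and regular. By Lemma~\ref{lem:divisors}, we can extend
$\eps$ to $\cA'$ by sending $z_i$ to the unit $t_i/\eps(h_{D_i})$.
Consider the $K$-algebra homomorphism
\[
j\colon K[t_1^{\pm1},\dots,t_r^{\pm1}]\to\Frac\cA',
\qquad j(t_i)=z_ih_{D_i}.
\]
By~\eqref{eqn:factor}, $j(gt^n)$ is a unit of $\cA'$ times
$h_{\Div(gt^n)}$. Hence $j(\cB)\subseteq\cA'$. The endomorphism
$\eps\circ j$ of the domain $\cB$ fixes $B$ and each $t_i$. Clearing
denominators, we see that it is the identity. Thus $\cB$ is a retract of
$\cA'$, and Theorem~\ref{thm:Costa} applies.
\end{proof}

In particular, the natural surjection
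\begin{equation}\label{eqn:sym}
\Sym_\cK(\fM/\fM^2)\longrightarrow\gr_\fM\cB
\end{equation}
is an isomorphism. Indeed, its source is free over $\cK$, and it becomes
an isomorphism over $\Frac\cK$ because $\cB_\fM$ is regular.

\subsection{Choosing the chart}\label{ss:chart}
We next examine which monomials are needed to write the elements $\pi$
and $h_E$.

\begin{lemma}\label{lem:monomials}
\begin{enumerate}
\item For each $\pi\in\cE$ there is $p_\pi\in\NN^s$ such that $p_\pi'=0$
and $p_\pi\equiv\deg\pi\pmod{w(L)}$.
\item Let $E\neq0$ be an effective divisor. Then $h_E$ is an $A$-linear
combination of monomials of degree $\deg h_E$ whose exponents $p$
satisfy $p'\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $\pi$ is an $A$-linear combination of monomials of its
degree. Since $\eps(\pi)\notin\fM$, one of them has an exponent $p$ with
$p'=0$. This proves (1).

For (2), we may suppose that there is a monomial $\mu$ of degree
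$\deg h_E$ whose exponent $p$ has $p'=0$, as otherwise there is nothing
to prove. Then $g=\eps(h_E)/\eps(\mu)$ is an element of $B$ with divisor
$E$. Taking degrees in~\eqref{eqn:factor}, we get
\[
p+\sum_{\pi\in\cE}v_\pi(g)p_\pi=w(m)\qquad\text{for some }m\in L.
\]
All terms on the left are nonnegative, and their first $r$ coordinates
vanish. By~\eqref{eqn:w} we have $m=0$, and so $p=0$. Thus $\mu$ is a
unit and $h_E=a\mu$ with $a\in A$. Since $e(a)=g$ is not a unit,
$a\in\fm=\alpha(M^+)A$. For $m\in M^+$, the monomial $\alpha(m)\mu$ has
exponent $w(m)$, and $w(m)'\neq0$.
\end{proof}

The next lemma recognizes toric charts of $B$ by their divisors. For
$a\in\NN^c$ we write $|a|=a_1+\dots+a_c$.

\begin{lemma}\label{lem:chart}
Suppose that the classes of $t_1,\dots,t_c$ form a basis of
$\fM/\fM^2$, and let
\[
H=\Big\{a\in\NN^c\ \Big|\ \sum_{l=1}^ca_lD_l\text{ is principal}\Big\}.
\]
Any homomorphism $\beta\colon H\to B\smallsetminus\{0\}$ with
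$\dv\beta(a)=\sum a_lD_l$ is a toric chart. Moreover, the filtration
$J_n=B\cap\fM^n$ defines the $\fn$-adic topology, and the elements
$\beta(a)$ with $|a|=n$ give a $\kk$-basis of $J_n/J_{n+1}$.
\end{lemma}

\begin{proof}
As the intersection of $\NN^c$ with a lattice, $H$ is a positive normal
affine monoid. The space $J_n/J_{n+1}$ is the degree zero part of
$\fM^n/\fM^{n+1}$, and $\beta(a)$ is a homogeneous unit of $\cB$ times
$t^a$. So the assertion on bases follows from~\eqref{eqn:sym}.

Clearly $\fn^n\subseteq J_n$. Fix $k\ge1$. By Krull's intersection
theorem, a homogeneous element of $\bigcap_n\fM^n(\cB/\fn^k\cB)$ is
killed by an element outside $\fM$. Its annihilator is homogeneous, and
therefore contains a unit. So this intersection is zero. Since $B/\fn^k$
has finite length, $J_n\subseteq\fn^k$ for $n\gg0$.

We have $\fn=J_1=\beta(H^+)B+J_n$ for all $n\geq1$. Taking $k=2$ above,
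Nakayama's lemma gives $\fn=\beta(H^+)B$. Consequently
\[
\#\{a\in H\mid|a|<n\}\ \le\ \operatorname{length}(B/\fn^n)\ \le\
\#(H\smallsetminus nH^+),
\]
where $nH^+$ is the set of sums of $n$ elements of $H^+$. Both bounds
have growth order $n^{\rank H}$, so $\dim B=\rank H$.
\end{proof}

We now drop assumption~\eqref{eqn:nonzero}.

\begin{theorem}\label{thm:main}
Let $\alpha\colon M\to A$ be a toric chart and let $e\colon A\to B$ be a
retraction. Then $F=\{m\in M\mid e(\alpha(m))\neq0\}$ is a face of $M$,
and there is a local retract $N$ of $F$ such that $e\circ\alpha|_N$ is a
toric chart of $B$.
\end{theorem}

\begin{proof}
The set $F$ is a face because $B$ is a domain. The map $e$ factors
through $A/\alpha(M\smallsetminus F)A$, and $B$ is a retract of this
ring. By Theorem~\ref{thm:Kato}(2), we may assume that $F=M$, which
is~\eqref{eqn:nonzero}.

Choose homogeneous $y_1,\dots,y_c\in\fM$ that give a basis of
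$\fM/\fM^2$, and put $E_l=\Div y_l$. By Lemma~\ref{lem:divisors}, the
elements $\eps(h_{E_l})$ also give a basis. Expand each $h_{E_l}$ as in
Lemma~\ref{lem:monomials}(2). By multilinearity of the determinant, we
can select one monomial $\mu_l$ from each expansion so that the classes
of $\eps(\mu_1),\dots,\eps(\mu_c)$ have nonzero determinant. This
determinant is homogeneous, and hence invertible in $\cK$. So these
classes form a basis.

Let $p_l$ be the exponent of $\mu_l$. The element $\eps(\mu_l)$ is a
unit times $t^{p_l'}$, and every $t_i$ lies in $\fM$. Hence
$p_1',\dots,p_c'$ are distinct standard basis vectors of $\ZZ^r$. After
renumbering, they are the first $c$ of them, in order. Then
$t_1,\dots,t_c$ give a basis of $\fM/\fM^2$. Also, $E_l$ is linearly
equivalent to $D_l$, because $\eps(h_{E_l})$ and $\eps(\mu_l)$ have the
same degree.

Let $H$ be as in Lemma~\ref{lem:chart}. For $a\in H$ there is
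$g_a\in B$, unique up to a unit, with $\dv g_a=\sum a_lE_l$. The vector
\[
\sum_{l=1}^ca_lp_l+\sum_{\pi\in\cE}v_\pi(g_a)p_\pi\ \in\ \NN^s
\]
depends additively on $a$. Taking degrees in~\eqref{eqn:factor} shows
that it lies in $w(L)$. By~\eqref{eqn:w}, it equals $w(\sigma(a))$ for a
homomorphism $\sigma\colon H\to M$. By construction,
\begin{equation}\label{eqn:sigma}
w(\sigma(a))'=(a_1,\dots,a_c,0,\dots,0).
\end{equation}
Thus $\sigma$ is injective and $\dv e(\alpha(\sigma(a)))=\sum a_lD_l$.
Put $N=\sigma(H)$. By Lemma~\ref{lem:chart}, $e\circ\alpha|_N$ is a toric
chart of $B$.

It remains to retract $M$ onto $N$. Each $t_i$ has a nonzero initial
form in $\gr_\fM\cB$. By~\eqref{eqn:sym}, this form is a polynomial of
positive degree in the classes of $t_1,\dots,t_c$, with coefficients in
$\cK$, and it is homogeneous for the $\ZZ^r$-grading. Let
$q_i\in\NN^c\smallsetminus\{0\}$ be the exponent of one of its terms.
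Then $D_i$ is linearly equivalent to $\sum_lq_{il}D_l$, and $q_i$ is the
$i$th standard basis vector when $i\le c$. Since $\sum w_i(m)D_i$ is
principal, the formula
\[
\rho(m)=\sum_{i=1}^rw_i(m)q_i
\]
defines a homomorphism $\rho\colon M\to H$. We have
$\rho\circ\sigma=\mathrm{id}$ by~\eqref{eqn:sigma}, and
$\rho^{-1}(0)=\{0\}$ by~\eqref{eqn:w}. So $\sigma\circ\rho$ is the
required retraction.
\end{proof}

\begin{corollary}\label{cor:classification}
Let $\kk$ be a field and let $M$ be a positive normal affine monoid. A
$\kk$-algebra is isomorphic to an algebra retract of $\kk[[M]]$ if and
only if it is isomorphic to $\kk[[N]]$ for a local retract $N$ of a face
of $M$. There are at most $2^\nu$ isomorphism classes of such algebras,
where $\nu$ is the embedding dimension of $\kk[[M]]$.
\end{corollary}

\begin{proof}
A retract $B$ is complete. The chart in Theorem~\ref{thm:main} gives a
surjection $\kk[[N]]\to B$ between domains of the same dimension, and
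this is an isomorphism. Conversely, a local retraction
$\rho\colon F\to N$ has finite fibers. It therefore induces a retraction
$\kk[[F]]\to\kk[[N]]$, which we compose with the projection
$\kk[[M]]\to\kk[[F]]$. The bound holds because $N$ is generated by a
subset of the Hilbert basis of $M$.
\end{proof}

\begin{corollary}\label{cor:varieties}
Let $X$ be a scheme whose local rings are log regular, for instance a
normal toric variety. If the identity of a scheme $Y$ factors through
$X$, then the local rings of $Y$ are log regular. In particular, this
holds if $Y\times\mathbb A^n$ is a normal toric variety.
\end{corollary}

\begin{proof}
Each local ring of $Y$ is a retract of a local ring of $X$.
\end{proof}

\section{Retracts of Nonnormal Monoid Algebras}\label{s:nonnormal}

In this section $\kk$ is algebraically closed. By
Corollary~\ref{cor:classification}, the normalization of a retract will
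carry a torus action of full rank. We need to find one that preserves
the retract itself.

\subsection{Rescaling monomials}\label{ss:rescaling}
Let $A=\kk[[M]]$ with $M$ normal and $\alpha(m)=x^m$. Let
$e\colon A\to B$ be a $\kk$-algebra retraction that
satisfies~\eqref{eqn:nonzero}, and keep the notation of
Section~\ref{s:normal}. For $\lambda\in\kk^r$, with the convention
$0^0=1$, define continuous endomorphisms
\[
\theta_\lambda\colon A\to A,\quad x^m\mapsto\lambda^{w(m)'}x^m,
\qquad\text{and}\qquad
\varphi_\lambda=e\circ\theta_\lambda|_B\colon B\to B.
\]
For $c\le r$ we identify $(\kk^\times)^c$ with
$(\kk^\times)^c\times\{0\}\subseteq\kk^r$, and we write $\mathbf 1$ for
its identity element.

\begin{proposition}\label{prop:rescaling}
After renumbering $D_1,\dots,D_r$, the classes of $t_1,\dots,t_c$ form a
basis of $\fM/\fM^2$, and the following holds for $H$, $\beta$ and $J_n$
as in Lemma~\ref{lem:chart}. For each $\lambda\in(\kk^\times)^c$, the
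map $\varphi_\lambda$ is an automorphism of the filtered ring $B$, and
\begin{equation}\label{eqn:diagonal}
\varphi_\lambda\varphi_{\mathbf 1}^{-1}(\beta(a))\equiv
\lambda^a\beta(a)\pmod{J_{|a|+1}}\qquad\text{for all }a\in H.
\end{equation}
\end{proposition}

\begin{proof}
Let $\lambda\in\kk^r$. Extend $\theta_\lambda$ to a graded endomorphism
of $\cA$ that sends $X_i$ to $\lambda_iX_i$ for $i\le r$, and fixes the
other $X_i$ and all $U^m$. The maps
$\eps_\lambda=\eps\circ\theta_\lambda$ and $\eps$ agree modulo $\fM$, as
one sees on $A$ and on the variables. So $\eps_\lambda(\pi)$ is a unit
for $\pi\in\cE$. We can therefore extend $\eps_\lambda$ to $\cA'$, with
$\eps_\lambda(z_i)=\eps(z_i)$. Then $\psi_\lambda=\eps_\lambda\circ j$ is
an endomorphism of $\cB$ that restricts to $\varphi_\lambda$ on $B$ and
is the identity modulo $\fM$. In particular it preserves $\fM$ and acts
$\cK$-linearly on $V=\fM/\fM^2$.

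By the proof of Theorem~\ref{thm:main}, some of the classes $\bar t_l$
form a basis of $V$. We have
$\psi_\lambda(t_l)=\eps(z_l)\eps_\lambda(h_{D_l})$. Expand $h_{D_l}$ as
in Lemma~\ref{lem:monomials}(2). Modulo $\fM^2$, only the monomials with
$|p'|=1$ contribute, and their coefficients matter only modulo $\fm$.
Hence there are homogeneous linear forms $\ell_1,\dots,\ell_r$ on $V$,
independent of $\lambda$, such that
\[
\psi_\lambda(v)=\sum_{i=1}^r\lambda_i\,\ell_i(v)\,\bar t_i
\qquad\text{for }v\in V.
\]
When all $r$ coordinates of $\lambda$ equal $1$, this map is the
identity. Let $c=\rank V$. By the Cauchy--Binet formula, there is a set
of $c$ indices for which both the $\ell_i$ and the $\bar t_i$ have
nonzero determinant. These determinants are homogeneous, and hence
invertible. Renumber so that the indices are $1,\dots,c$.

For $\lambda\in(\kk^\times)^c$, the map $\psi_\lambda$ is now invertible
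on $V$, and $\psi_\lambda\psi_{\mathbf 1}^{-1}$ multiplies $\bar t_i$ by
$\lambda_i$ for $i\le c$. By~\eqref{eqn:sym}, the ring
$\bigoplus_nJ_n/J_{n+1}$ is the part of $\Sym_\cK V$ of $\ZZ^r$-degree
zero. So $\varphi_\lambda$ is bijective on this ring, and hence on the
complete ring $B$, and~\eqref{eqn:diagonal} holds.
\end{proof}

\subsection{The general case}\label{ss:general}

\begin{theorem}\label{thm:nonnormal}
Let $\kk$ be algebraically closed and let $S$ be a positive affine
monoid. Every $\kk$-algebra retract $R$ of $\kk[[S]]$ is isomorphic to
$\kk[[N]]$ for a positive affine monoid $N$.
\end{theorem}

\begin{proof}
Let $e$ be the retraction. Replacing $S$ by a face, we may assume that
$e(x^m)\neq0$ for all $m\in S$. Put $M=\ZZ S\cap\RR_{\ge0}S$. The
normalization $A=\kk[[M]]$ of $\kk[[S]]$ is contained in the
localization of $\kk[[S]]$ at its monomials. So $e$ extends to a map
$A\to\Frac R$. Its image is integral over $R$, and hence lies in the
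normalization $B$ of $R$. Moreover $B\subseteq A$, and clearing
denominators shows that $e$ is the identity on $B$. We are thus in the
setting of Proposition~\ref{prop:rescaling}. Since $\theta_\lambda$
preserves $\kk[[S]]$, every $\varphi_\lambda$ maps $R$ into $R$.

Let $G_n\subseteq\mathrm{GL}(B/J_n)$ be the closed subgroup generated by
the maps $\varphi_\lambda\varphi_{\mathbf 1}^{-1}$ with
$\lambda\in(\kk^\times)^c$. These maps depend polynomially on $\lambda$,
because $e(x^m)\in J_n$ for almost all $m$, and they include the
identity. So $G_n$ is connected~\cite[Proposition~2.2]{Bor91}. It
consists of filtered algebra automorphisms that preserve the image $R_n$
of $R$ in $B/J_n$. By~\eqref{eqn:diagonal}, it is triangular in the
basis $\{\beta(a)\mid a\in H,\ |a|<n\}$, with pairwise distinct diagonal
characters $\chi_a$. A connected solvable group is the semidirect
product of any maximal torus with its unipotent
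radical~\cite[Theorem~10.6]{Bor91}. Hence the $\chi_a$ remain distinct on
every maximal torus of $G_n$.

The natural maps $G_{n+1}\to G_n$ are surjective. Surjections carry
maximal tori onto maximal tori~\cite[Proposition~11.14]{Bor91}, and
maximal tori are conjugate. So we can choose maximal tori
$T_n\subseteq G_n$ such that $T_{n+1}$ maps onto $T_n$. The weight
spaces of $T_n$ in $B/J_n$ are one-dimensional. Passing to the limit, we
find for each $a\in H$ a unique element
\[
b_a\in\beta(a)+J_{|a|+1}
\]
whose image in $B/J_n$ is a weight vector for every $n>|a|$. Uniqueness
implies $b_ab_{a'}=b_{a+a'}$. Thus $x^a\mapsto b_a$ defines an
isomorphism $\kk[[H]]\to B$.

Each $R_n$ is $T_n$-stable, so it is spanned by the images of some of
the $b_a$. The maps $R_{n+1}\to R_n$ are surjective, so whether $b_a$
occurs in $R_n$ does not depend on $n>|a|$. Let $N$ be the submonoid of
those $a\in H$ that occur. The ring $B$ is finite over the complete ring
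$R$, so $R$ is closed in $B$. Therefore
\[
R=\varprojlim R_n=\prod_{a\in N}\kk\,b_a.
\]
Finally, $N\subseteq\NN^c$ is generated by its irreducible elements. The
corresponding $b_a$ are linearly independent modulo the square of the
maximal ideal of $R$. As $R$ is Noetherian, there are finitely many of
them.
\end{proof}

For a lattice polytope $P\subseteq\RR^d$, let $S_P$ be the monoid
generated by $(P\cap\ZZ^d)\times\{1\}$. The algebra $\kk[S_P]$, graded by
the last coordinate, is called \emph{polytopal}.

\begin{corollary}\label{cor:polytopal}
Over an algebraically closed field, a graded algebra retract $R$ of
$\kk[S_P]$ is isomorphic to a polytopal algebra.
\end{corollary}

\begin{proof}
The completion of $R$ is a retract of $\kk[[S_P]]$, so it is isomorphic
to some $\kk[[N]]$. Since $R$ is generated in degree one, it is the
associated graded ring of $\kk[[N]]$ at its maximal ideal. As $R$ is a
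domain, the order of $x^a$ is additive in $a$. Hence $R\cong\kk[N]$,
with $N$ generated in degree one.

Let $Q$ be the convex hull of these generators, and let
$q\in Q\cap\ZZ N$. Then $x^q\in\Frac R$ is homogeneous of degree one and
integral over $R$. It therefore lies in the degree one part of the
normalization of $\kk[S_P]$, which equals that of $\kk[S_P]$.
By~\eqref{eqn:intersection}, $x^q\in R$. So $N=S_Q$ with respect to the
lattice $\ZZ N$.
\end{proof}

\begin{example}
Let $P$ be the hexagon with vertices $\pm(1,0)$, $\pm(0,1)$, $\pm(1,1)$,
and let $M=S_P$. This monoid is normal, and all of its proper faces are
free. Let $N$ be generated by $(-1,0,1)$, $o=(0,0,1)$ and $(1,0,1)$. The
map $(a,b,n)\mapsto(a,0,n)$ shows that $N$ is a local retract of $M$. It
induces a retraction
\[
\ZZ_p[[M]]/(p-x^o)\longrightarrow\ZZ_p[[N]]/(p-x^o)
\cong\ZZ_p[[u,v]]/(uv-p^2).
\]
Thus the faces of $M$ do not account for all retracts.

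A submonoid of rank at most two that is generated by lattice points of
$P$ is either free or isomorphic to $N$. Now let $A$ be any ring with a
toric chart $M\to A$. A proper retract of $A$ is a proper quotient of a
three-dimensional domain, so it has dimension at most two. By
Theorem~\ref{thm:main}, it is regular or has a toric chart with monoid
$N$.
\end{example}

\end{document}
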